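\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{f^{\rm in}}
\newcommand{\dd}{{\rm d}}
\def\prf{\noindent\textit{Proof:} }
\def\prfe{\hspace*{\fill} $\Box$\par\smallskip}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{The Boltzmann--Grad limit of a relativistic\\ hard-sphere gas for long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A gas of hard spheres in Minkowski space is introduced. Its law of motion is deterministic, causal and Poincar\'e invariant, and every collision conserves energy, momentum and angular momentum. For Poisson initial data it is proved that, in the Boltzmann--Grad limit, the empirical measure converges to the solution of the relativistic Boltzmann equation with constant differential cross section. The convergence holds on every interval of time in which this solution is bounded in $L^1_pL^\infty_x$. Neither the time nor the data are assumed to be small.
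\end{abstract}

\section{Introduction}
The aim of this paper is to derive the relativistic Boltzmann equation from a deterministic particle system which obeys the principles of special relativity, for as long as the solution of the kinetic equation stays bounded. The equation and the particle system are described first, and the result is stated in theorem \ref{main}.

Units are chosen so that the speed of light $c$, the rest mass and the total cross section equal one. A momentum $p\in\R^3$ is identified with the four-vector $(p_0,p)$, $p_0=\sqrt{1+|p|^2}$, and $\widehat p=p/p_0$ is the velocity. The Minkowski product $\langle\cdot,\cdot\rangle$ has signature $(+---)$. For two events, $y\preceq y'$ means that $y$ lies in the causal past of $y'$. The equation is
\begin{equation}\label{bol}
\partial_tf+\widehat p\cdot\nabla_xf=Q^+(f,f)-\nu[f]f,\qquad x,p\in\R^3,
\end{equation}
where
\[
Q^+(g,h)(p)=\int_{\R^3}\!\int_{\D}v(p,q)g(p')h(q')\,\dd\beta\,\dd q,\qquad \nu[h](p)=\int_{\R^3}v(p,q)h(q)\,\dd q .
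\]
Here $v=\sqrt{\gamma^2-1}/(p_0q_0)\le2$, with $\gamma=\langle p,q\rangle$, is the M{\o}ller velocity. The impact vector $\beta$ ranges over the open unit disc $\D$ of the spacelike plane orthogonal to $p$ and $q$, and $\dd\beta$ is the area normalized to one. The outgoing momenta are
\begin{equation}\label{rule}
\begin{gathered}
p'=p+\langle p-q,\omega\rangle\omega,\qquad q'=q-\langle p-q,\omega\rangle\omega,\\
\omega=\beta-\sqrt{1-|\beta|^2}\,\frac{p-q}{\sqrt{2\gamma-2}}.
\end{gathered}
\end{equation}
In the center of mass system this is the specular reflection with unit normal $\omega$. Thus the scattering is isotropic and (\ref{bol}) is the equation with constant cross section considered by Calogero \cite{Cal}. We refer to \cite{GLW,St2} for the equivalent forms of $Q^+$, and for the invariance of $v\,\dd p\,\dd q\,\dd\beta$ under the exchange of incoming and outgoing momenta.

The particles are spheres of diameter $\eps$. Two timelike lines with momenta $p\ne q$ are joined by exactly one vector orthogonal to both. We say that they \emph{meet} if this vector, taken from the second line to the first, is $\eps\beta$ with $\beta\in\D$. In that case there are unique \emph{contact events} $y^{(0)}$, $\tilde y^{(0)}$ on the two lines with $y^{(0)}-\tilde y^{(0)}=\eps\omega$. They mark the instant at which, in the center of mass system, the two centers have approached to the distance $\eps$.

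One would like to apply (\ref{rule}) at the contact events. But these are spacelike separated, so that a particle cannot know whether a third one has just deflected its partner. A causal law has to settle the matter slightly in advance. Define the events of \emph{level} $i$ by
\[
y^{(i)}=y^{(0)}-\eps(4\gamma)^ip,\qquad \tilde y^{(i)}=\tilde y^{(0)}-\eps(4\gamma)^iq,\qquad i=1,\dots,4,
\]
the contact events having level $0$. The law of motion is the following.
\begin{itemize}
\item[(H1)] Between collisions each particle moves on a straight line. If the lines of two particles meet and both pass through their events of level $4$, the meeting is \emph{announced}. For each of the two it is then \emph{pending} from level $2$ (included) to level $0$ (excluded).
\item[(H2)] At its event of level $2$ a particle \emph{confirms} an announced meeting, unless it has collided since the announcement, or another meeting announced since its last collision is pending for it.
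\item[(H3)] If both particles confirm, they collide: their momenta change according to (\ref{rule}) at the contact events. Otherwise the meeting produces no deflection.
\end{itemize}
Only Minkowski products enter these rules, which are therefore Poincar\'e invariant. A collision conserves $p+q$. It also conserves the angular momentum tensor, since the momentum transfer is parallel to $y^{(0)}-\tilde y^{(0)}$. By lemma \ref{dyn} below, the rules determine the motion for all $t\ge0$, and each deflection depends only on its past light cone. If $c$ is restored and sent to infinity, the delays vanish and (\ref{rule}) becomes the collision rule of classical hard spheres.

The result is formulated with the norm used in \cite{Cal},
\[
\|g\|_{0,1}=\int_{\R^3}|g(p)|_0\,\dd p,\qquad |g(p)|_0=\sup_{x\in\R^3}|g(x,p)|.
\]
Solutions of (\ref{bol}) are understood in the mild sense, for all $(t,x)$ and almost all $p$.

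\begin{Theorem}\label{main}
Let $T>0$ be arbitrary. Let $f\ge0$ be a solution of (\ref{bol}) on $[0,T]$, with continuous initial datum $\fin$, such that $\sup_{t\le T}\|f(t)\|_{0,1}<\infty$. Let the initial states of the particles form a Poisson process on $\R^3\times\R^3$ with intensity $\mu\fin$, where $\mu\pi\eps^2=1$, and let $(x_i(t),p_i(t))$ be their motion under (H1)--(H3). Then
\[
\lim_{\eps\to0}\E\,\Big|\frac1\mu\sum_i\varphi(x_i(t),p_i(t))-\int\varphi f(t)\,\dd x\,\dd p\Big|=0,\qquad t\in[0,T],
\]
for every bounded continuous function $\varphi$ which vanishes for large $|x|$.
\end{Theorem}

The sum is dominated by a multiple of a Poisson variable, so all moments converge as well. Hence the rescaled correlation functions tend weakly to the tensor powers of $f(t)$, i.e., chaos is propagated. The total mass may be infinite, and periodic solutions are included.

The theorem applies for all times to the solutions near equilibrium of Glassey and Strauss \cite{GS}. It applies also to the large solutions of \cite{Cal}, which exist on an interval independent of $c$ and have a Newtonian limit. For these, letting $\eps\to0$ and then $c\to\infty$ leads from (H1)--(H3) to the classical Boltzmann equation. Global Newtonian limits were obtained in \cite{St1,COWX}.

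Some comments on earlier work are in order. The classical Boltzmann equation was derived by Lanford \cite{L} for short times, see also \cite{GST}, and by Illner and Pulvirenti \cite{IP} near vacuum. Deng, Hani and Ma \cite{DHM} reached the whole lifespan of a regular solution, and an extension to radial potentials is given in \cite{OAI}. Long times had been treated before for stochastic collisions \cite{R} and for annihilating particles \cite{MT}.

In the relativistic case the choice of a particle system is itself a difficulty, because of the no-interaction theorem \cite{CJS}. Invariant laws with spacelike action at a distance go back to \cite{VW}. Invariant collision criteria are used in the cascade models of nuclear physics, whose conflict with causality was discussed in \cite{K}. A random one-particle dynamics associated with (\ref{bol}) is studied in \cite{BD}. To our knowledge, (\ref{bol}) had not been derived from a deterministic Poincar\'e invariant system, even for short times.

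Theorem \ref{main} is a relativistic counterpart of \cite{DHM}, but it does not contain that result. It gives no rate of convergence, its proof is not uniform in $c$, and the rule (H2), like any retarded law, is not invariant under time reversal.

The proof does not use the cumulant expansions of \cite{DHM}. The gas is compared with a truncated gas, in which a particle is deleted when its history involves more than $K$ particles. The truncated gas converges for all times, and the problem is to show that the discrepancies between the two gases do not multiply too fast. This would be easy if a particle were independent of the discrepancies which it meets. To make it so, its ancestors are removed from the initial configuration. The removal may alter the discrepancy, but only through an earlier meeting, to which the same procedure is applied. In this way a chain of meetings is produced, and \emph{by causality each lies in the past light cone of the preceding one}. In a long chain most of them are therefore very close to each other. This makes long chains improbable, however large $T$ is.

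Some tools are borrowed. The decomposition by the size of the history is a form of Wild's sum \cite{W}, relative translations are used as tree variables as in \cite{BGSS}, and the removal of particles is in the spirit of the cavity method for random graphs.

The notation $g\lesssim h$ means $g\le Ch$. Here and below $C$ is independent of $\eps$ and $K$, unless a subscript indicates otherwise. The symbols $O$ and $o$ refer to $\eps\to0$ with $K$ fixed.

\section{Proof of the main theorem}
A \emph{configuration} $X$ is a set of initial states, finitely many in each bounded region of space. It is convenient to list in advance all the free flights which could occur.

The \emph{initial ray} of a particle is its free world line for $t\ge0$. It has \emph{size} one and the particle is its \emph{carrier}. Two rays $a,b$ with different carriers form an \emph{encounter} $e=\{a,b\}$ if their lines meet and the events of level $4$ lie on $a$ and $b$. The event of level $i$ on $a$ is denoted by $e^i_a$. The encounter has two incoming rays $a,b$ and two outgoing rays. The latter are the half-lines which start at $e_a^0$, $e_b^0$ with the momenta (\ref{rule}). They have the same carriers as $a,b$ and size $|a|+|b|$.

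Rays are generated recursively in this way and are distinguished by how they are generated. The encounters needed to generate a ray form its \emph{ancestry}, and the particles needed are its \emph{ancestors}. A \emph{point} is a pair $(a,y)$, where $y$ is an event on the ray $a$.

Let $J(e)$, $I(a)$, $A(a,y)\in\{0,1\}$ indicate that $e$ is a collision, that $a$ is \emph{born}, and that $(a,y)$ is \emph{alive}, i.e., occupied by its carrier. Thus $I(a)=1$ for an initial ray and $I(a)=J(e)$ for an outgoing ray of $e$. A \emph{rival} of $e=\{a,b\}$ on $a$ is another encounter $\tilde e=\{a,d\}$ with $e_a^2\in[\tilde e_a^2,\tilde e_a^0)$. The rules (H1)--(H3) read
\begin{align}
A(a,y)&=I(a)-\sum_{e=\{a,b\}:\ e_a^0\preceq y}J(e),\label{alive}\\
J(e)&=A(a,e_a^2)\,A(b,e_b^2)\prod_{\tilde e}\big(1-A(d,\tilde e_d^4)\big),\label{coll}
\end{align}
where the product runs over the rivals on $a$ and on $b$. The points in (\ref{coll}) are called the \emph{inputs} of $e$, the first two being the \emph{main} inputs.

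\begin{Lemma}\label{dyn}
(a) Each event of level $i+1$ is in the past of both events of level $i$.

(b) For every configuration, (\ref{alive})--(\ref{coll}) have a unique solution. The inputs of an encounter are in the past of both its contact events, and earlier by a time at least $\eps$.

(c) Among the four rays of an encounter, only the incoming pair forms an encounter.

(d) Fix a line with momentum $p$ and a level $i$. The lines with momentum $q$ which meet it are parametrized by $\beta$ and by the time $t$ of the event of level $i$ on the fixed line. If $\xi$ is their position at time zero, then $\mu\,\dd\xi=v(p,q)\,\dd t\,\dd\beta$.
\end{Lemma}
\prf The vector $2\gamma q-p$ is future timelike. So is $2\gamma q+\omega$, because $\langle\omega,q\rangle^2\le(\gamma-1)/2$. Hence $\eps\omega-sp+s'q$ is future timelike whenever $s\ge0$ and $s'\ge2\gamma(s+\eps)$. With the symmetry between the two lines this gives (a).

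The inputs of $e$ are therefore in the past of both $e_a^1$ and $e_b^1$, which is the second claim in (b). Each generation of rays takes a time at least $\eps$, so only finitely many rays start in the past of a given event, and (\ref{alive})--(\ref{coll}) can be solved by induction on time. A ray is incoming in at most one collision, since at a second one it would either be no longer alive or have the first as a rival. Thus $A\in\{0,1\}$.

For (c), rays with the same carrier are excluded by definition, and the outgoing rays are already receding when they start. The lines with momenta $p$ and $q'$ are joined by $\eps\omega$, which is orthogonal to $p-q'$. Removing its component along the timelike vector $p+q'$ does not decrease its length, so these lines do not meet. The same holds for $p'$ and $q$.

Finally, the determinant of $(1,\widehat p)$, $(1,\widehat q)$ and an orthonormal basis of the plane of $\D$ is $\pm v$. This gives (d) when $t$ is the time of closest approach. Passing to level $i$ shifts $t$ by a function of $\beta$.\prfe

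Given an integer $K$, the \emph{truncated gas} is defined by the same equations, except that rays of size larger than $K$ are never born. Its indicators are denoted by $J_K,I_K,A_K$. Its limit will be $f^K=f_1+\dots+f_K$, where
\begin{equation}\label{wild}
(\partial_t+\widehat p\cdot\nabla_x+\nu[f^K])f_n=\sum_{i+j=n}Q^+(f_i,f_j),\qquad f_n(0)=\delta_{n1}\fin .
\end{equation}
Note that $|\nu[g]|\le2\|g\|_{0,1}$ and $\|Q^+(g,h)\|_{0,1}\le2\|g\|_{0,1}\|h\|_{0,1}$. Since the gain terms are triangular, (\ref{wild}) has a unique global nonnegative solution.

\begin{Lemma}\label{pde}
There exist $\lambda>1$ and $\bar f\in L^1(\R^3)$ such that, for all large $K$ and $t\le T$, one has $\|f^K(t)-f(t)\|_{0,1}\lesssim\lambda^{-K}$ and
\begin{equation}\label{major}
\lambda\fin(\xi,p)+\sum_{i+j\le K}\lambda^{i+j}\int_0^TQ^+(f_i,f_j)(s,\xi+\widehat ps,p)\,\dd s\le\bar f(p).
\end{equation}
\end{Lemma}
\prf By continuous dependence, for small $\eta>0$ and $\lambda=1+\eta$ the problem
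\[
(\partial_t+\widehat p\cdot\nabla_x+\nu[f]-\eta)G=Q^+(G,G),\qquad G(0)=\lambda\fin,
\]
has a solution $G\ge0$ with bounded norm on $[0,T]$. As long as $\|f^K-f\|_{0,1}\le\eta/2$, we have $\nu[f^K]\ge\nu[f]-\eta$, and induction on $m$ gives $\sum_{n\le m}\lambda^nf_n\le G$. Then $f^K$ solves (\ref{bol}) up to an error bounded by $\lambda^{-K}Q^+(G,G)$. Gr\"onwall's inequality yields $\|f^K-f\|_{0,1}\lesssim\lambda^{-K}$, so for large $K$ these bounds persist up to time $T$. Take $\bar f=\lambda|\fin|_0+\int_0^TQ^+(|G|_0,|G|_0)\,\dd s$.\prfe

From now on $X$ is the Poisson process of theorem \ref{main}, and $K$ and a large radius $R$ are fixed. Expectations will be computed with Mecke's formula \cite[Chapter 4]{LP}: for $F\ge0$,
\begin{equation}\label{mecke}
\E\sum_{Z=(z_1,\dots,z_n)}F(Z,X\setminus Z)=\int\E F(Z,X)\prod_i\mu\fin(z_i)\,\dd z_i,
\end{equation}
where the sum runs over the $n$-tuples of distinct particles of $X$.

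A \emph{test family} $\Gamma$ is a finite set of timelike segments. Encounters of a ray with a segment are defined as for two rays, but have no outgoing rays and no effect on the motion. The family is \emph{free in $X$} if $A_K(a,e_a^2)=0$ for every such encounter $e$ of a ray $a$ whose events of level $4$ are not later than $T$. We put
\[
V(\Gamma)=\exp\Big(-\sum_{\sigma\in\Gamma}\int_\sigma\nu[f^K]\,\dd t\Big).
\]
We write $\Gamma_\eps\to\Gamma$ if the momenta are fixed, the endpoints converge, and the segments of $\Gamma$ lie in $0\le t\le T$ and on distinct lines. The next statement is proved in section 3, with the help of lemmas \ref{trees} and \ref{cavity} only.

\begin{Proposition}\label{trunc}
(a) If $\Gamma_\eps\to\Gamma$, the probability that $\Gamma_\eps$ is free in $X$ tends to $V(\Gamma)$.

(b) The conclusion of theorem \ref{main} holds at time $T$ for the truncated gas, with $f^K$ in place of $f$.
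\end{Proposition}

Consider the graph whose vertices are the particles, and whose \emph{edges} are the encounters between rays of size at most $K$ with events of level $4$ not later than $T$. An edge joins the two carriers. When a family $\Gamma_\eps\to\Gamma$ is given, it is represented by one more vertex $o$, and its encounters give edges in the same way.

A \emph{diagram} is a finite connected subgraph which contains, with each edge, the ancestry of its incoming rays. The rays of a diagram are the initial rays of its particles and the rays of its edges. A subgraph is \emph{degenerate} if it contains
\begin{itemize}
\item[(i)] a cycle (a double edge counts as one), or
\item[(ii)] two edges whose intervals $[e_a^4,e_a^0]$ intersect on a common incoming ray $a$, or
\item[(iii)] an edge with a contact event later than $T$.
\end{itemize}
A \emph{tree} is a nondegenerate diagram. We shall count either the diagrams which contain $o$, or those which contain a particle starting in $|x|\le R$. In the second case the count is divided by $\mu$. A class of diagrams is \emph{negligible} if its expected count tends to zero.

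For a given number of particles there are finitely many combinatorial types of diagrams. Fix one and insert its edges one at a time, each after the ancestry of its incoming rays, and those at $o$ last. When an edge $e$ joins two components, lemma \ref{dyn}(d) allows us to replace their relative translation by $(t_e,\beta_e)$, where $t_e\in[0,T]$ is the time of an event of level $4$. For a type without cycles this gives
\begin{equation}\label{measure}
\frac1\mu\prod_i\mu\fin(x_i,p_i)\,\dd x_i\,\dd p_i=\dd\xi\,\prod_i\fin(x_i,p_i)\,\dd p_i\,\prod_ev_e\,\dd t_e\,\dd\beta_e .
\end{equation}
Here $\xi$ is the position at time zero of the line of any one chosen ray. If $o$ is present, $1/\mu$ and $\dd\xi$ are omitted. The discs $\D$ are identified by a measurable choice of bases.

The momenta of all rays depend only on the $p_i$ and $\beta_e$. For fixed parameters the lines converge as $\eps\to0$ to a \emph{limit tree}, in which the rays of $e$ pass through one event at time $t_e$. The right hand side of (\ref{measure}), restricted to the admissible times, converges to a measure $\dd\Lambda$. The bounds $\fin\le|\fin|_0$ and $v_e\le2$ provide the domination in this and all similar limits below.

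\begin{Lemma}\label{trees}
(a) For almost all parameters, whether or not the times are ordered, a limit tree has the following properties. Its rays have distinct velocities, different from those of $\Gamma$. The lines of two rays which belong to no common encounter are disjoint. If there is exactly one edge at $o$, the lines of the rays intersect those of $\Gamma$ only there. If $o$ is absent and the line of one ray is held fixed, the position of any other line is a nonconstant affine function of the times.

(b) The diagrams with a given number of particles have bounded expected count, and the degenerate ones are negligible.
\end{Lemma}
\prf We claim that, almost surely, the velocities of the rays are distinct and avoid any given straight line in $\R^3$, no three of them are collinear, and no two are collinear with a velocity of $\Gamma$. This is clear for the initial rays. When an encounter is inserted, each of $\widehat p',\widehat q'$ has a law without atoms on an ellipsoid, and so avoids any given line. It remains to consider triples $\widehat p',\widehat q',u$, where $u$ is an old velocity. The line through $\widehat p'$ and $\widehat q'$ contains $U=(p+q)/(p_0+q_0)$. Since $U$ lies strictly between $\widehat p$ and $\widehat q$, we have $u\ne U$ by induction. As $\widehat p'$ avoids the line through $u$ and $U$, the claim follows.

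The incidence relation between rays and encounters defines a graph without cycles. Given two rays $a\ne b$, let $e$ be the last encounter on the way from $a$ to $b$, and $r$ the ray which precedes it. If $a$ is held fixed, a change of $t_e$ translates the line of $b$ in the direction of $r$. This proves the last assertion in (a). If $r\ne a$, the directions of $a,r,b$ in $\R^4$ are independent, so the lines of $a$ and $b$ intersect for at most one value of $t_e$. Taking for $a$ the ray attached to $o$, the same argument shows that $b$ misses the lines of $\Gamma$. As for $a$ itself, its point of attachment almost surely lies on no second line of $\Gamma$, and it can intersect such a line only if its velocity belongs to a given straight line.

For (b), use as above the edges which join two components, and disregard the conditions imposed by the others. This bounds the expected count. The first edge which closes a cycle is either a second edge from a component to $o$ or, by lemma \ref{dyn}(c), an encounter between two rays of one component which belong to no common encounter. By (a), for almost all parameters this is impossible when $\eps$ is small. The cases (ii) and (iii) require $t_e=t_{\tilde e}$ and $t_e=T$ in the limit. Dominated convergence concludes the proof.\prfe

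Next we describe how the removal of particles affects the truncated gas. A \emph{path} $r_0,e_1,r_1,\dots,e_m,r_m$ is defined recursively. An initial ray is a path with $m=0$. A path \emph{leads to} the point $(r_m,y)$ if $m=0$, or if the contact event of $e_m$ on $r_m$ is in the past of $y$. If $e=\{r,d\}$ is an edge between two rays, a path which leads to $(r,e_r^2)$ can be extended by $e$ and by any of the three rays of $e$ other than $r$. The ray $d$ is called the \emph{side ray} at $e$. Adding to a path the ancestries of its side rays gives a diagram.

A tree with set of particles $Z$ is \emph{$L$-regular} if no path starting in $Z$ has $L$ encounters, and the part of the graph within distance $L+K+3$ of the tree is nondegenerate. It is \emph{regular} if this holds for some $L$.

When two configurations $X'\subset X''\subset X$ are compared, their indicators carry one and two primes. An indicator is zero on the rays which have an ancestor outside the configuration. A ray is \emph{real} if it is born in at least one of the two truncated gases. A path is \emph{active} if it starts in $X''\setminus X'$ and its side rays are real.

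\begin{Lemma}\label{cavity}
(a) The expected count of the trees with $n$ particles which are not $L$-regular tends to zero as $\eps\to0$ and then $L\to\infty$. In particular, the irregular ones are negligible.

In (b) and (c), let $Z$ be the set of particles of a regular tree.

(b) Let $X''\setminus X'\subset Z$. If $A_K'\ne A_K''$ at a point not later than $T$, an active path leads to this point. If $J_K'(e)\ne J_K''(e)$ and a contact event of $e$ is not later than $T$, an active path leads to a main input of $e$.

(c) Let $e$ be an edge, not in the tree, between a ray $d$ and a ray or a test segment of the tree. Then $d$ has no ancestor in $Z$, and $A_K(d,e_d^2)$ is the same for all configurations between $X\setminus Z$ and $X$.
\end{Lemma}
\prf (a) By lemma \ref{trees}(b) it suffices to consider the trees which remain trees when a path with $L$ encounters is added, together with the ancestries of its side rays. The path leaves the original tree after at most $n$ encounters and cannot return. Each later encounter brings a side ray with new ancestors, and contributes at most $C_K\,\dd t_e$ to (\ref{measure}). The limit times are ordered along the path. Hence the upper limit of the expected count is at most $C_{n,K}(C_KT)^{L-n}/(L-n)!$.

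(b) The two claims are proved together by induction on time. Suppose $A_K'(r,y)\ne A_K''(r,y)$. By (\ref{alive}), either $r$ is the initial ray of a particle of $X''\setminus X'$, or $r$ is a ray of an encounter $e$ with $J_K'(e)\ne J_K''(e)$ whose contact event on $r$ is in the past of $y$. In the second case the incoming rays of $e$ are real, and an active path leads to a main input of $e$. Unless its last ray is already $r$, extend it by $e$ and $r$.

Suppose now $J_K'(e)\ne J_K''(e)$. Then $e$ is an edge, and $A_K'\ne A_K''$ at one of its inputs, to which an active path leads by induction. Thus $e$ is within distance $L+2$ of $Z$, and none of its rivals is an edge. The input is therefore a main one.

(c) An ancestor of $d$ in $Z$ would produce a cycle. If $A_K(d,e_d^2)$ depended on the configuration, a path would lead from $Z$ to $(d,e_d^2)$. Every edge in the diagram of this path has a contact event in the past of $e_d^2$, and so differs from $e$. Again there would be a cycle.\prfe

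For a ray $a$, let $\Gamma(a)$ consist of the incoming rays of the encounters in its ancestry, each cut at the event of level $4$ of that encounter. The ray $a$ itself is not included. If $a$ belongs to a regular tree and $X\setminus Z\subset X'\subset X$, then
\begin{equation}\label{free}
a\text{ is born in the truncated gas of }X'\quad\Longrightarrow\quad\Gamma(a)\text{ is free in }X\setminus Z .
\end{equation}
Indeed, suppose that a segment of $\Gamma(a)$ has an encounter with a ray which is alive there in $X\setminus Z$. By lemma \ref{cavity}(c) this ray is alive in $X'$ too. No rival is an edge, so the encounter is a collision. Then a ray is incoming in two collisions, which is impossible.

Iterating the mild form of (\ref{wild}) and exchanging incoming and outgoing momenta, one finds that $f_n$ is a sum over the types of rays of size $n$. Two forms of this identity will be used. In both, $\dd\Lambda$ refers to the ancestry of $a$.
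\begin{itemize}
\item[(W1)] The image of $\sum_{|a|\le K}\lambda^{|a|}V(\Gamma(a))\,\dd\Lambda$ under the map to the line $(\xi,p)$ of $a$ has the left hand side of (\ref{major}) as its density.
\item[(W2)] Let $\Gamma(a,s)$ be $\Gamma(a)$ together with the part of $a$ before time $s$. Restrict to the rays starting before $s$ and, instead of integrating in $\xi$, prescribe the position $x$ of $a$ at time $s$. Then the image of $\sum_{|a|\le K}V(\Gamma(a,s))\,\dd\Lambda$ under the map to the momentum of $a$ is $f^K(s,x,p)\,\dd p$.
\end{itemize}

We can now compare the two gases. The set of \emph{discrepancies} is
\[
\B(X)=\{(a,y):A(a,y)\ne A_K(a,y)\}.
\]
A point $(d,y)$ is said to \emph{touch} a line, or a ray on that line, if the line meets that of $d$ and $y$ is the event of level $2$ or $4$ on $d$. The next lemma says that removing particles can alter a discrepancy only if their influence reaches either a deletion or an earlier discrepancy. Nothing is assumed about the rays of size larger than $K$.

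\begin{Lemma}\label{key}
Let $X'\subset X''\subset X$, with $X''\setminus X'$ contained in a regular tree. Suppose that a point, whose event $y$ is not later than $T$, belongs to $\B(X'')\setminus\B(X')$. Then there is an active path whose last ray $r$ has one of the following properties:
\begin{itemize}
\item[(A)] $|r|>K$;
\item[(B)] $r$ is touched by a point $(d,y')\in\B(X')$, and $y'\preceq w\preceq y$ for some event $w$ on $r$.
\end{itemize}
\end{Lemma}
\prf Put $\Delta A=A''-A'-A_K''+A_K'$ and define $\Delta J$ likewise. At the given point $\Delta A\ne0$. By (\ref{alive}) there is an encounter $e$, with a contact event in the past of $y$, such that either $\Delta J(e)\ne0$, or $J_K'(e)\ne J_K''(e)$ and the outgoing rays of $e$ have size larger than $K$. In the second case lemma \ref{cavity}(b) gives (A). In the first case, if $\Delta A\neq0$ at an input of $e$, repeat the argument at this input. The time decreases by at least $\eps$ at each step. So we may assume that $e=\{a,b\}$ has a contact event in the past of $y$, that $\Delta J(e)\ne0$, and that $\Delta A=0$ at all inputs of $e$.

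If $A_K'=A_K''$ at all inputs, then also $A'=A''$ there, and (\ref{coll}) gives $\Delta J(e)=0$. Hence $A_K'\ne A_K''$ at some input $P$, and an active path leads to $P$. In the same way $A'\ne A_K'$ at some input $P'$, i.e., $P'\in\B(X')$. At every input
\[
A''-A_K'=(A'-A_K')+(A_K''-A_K'),
\]
so $P=P'$ would give $A''-A_K'=\pm2$. Thus $P\ne P'$.

Moreover $e$ is a collision in at least one of the four gases. As $\Delta A=0$, at each main input one of $A',A_K',A_K''$ equals one. Therefore, if $a$ is not real, all its points up to $e_a^2$ belong to $\B(X')$. The same holds for $b$. Up to exchanging $a$ and $b$ there are two cases.

Suppose $P=(a,e_a^2)$. If $b$ is not real, then $(b,e_b^2)\in\B(X')$ touches $a$. If $P'$ is the main input on $b$ or comes from a rival on $a$, then $P'$ touches $a$. In both situations (B) holds with $r=a$ and $w=e_a^1$. Otherwise $b$ is real and $P'$ comes from a rival on $b$. Extend the path by $e$ and $b$, and take $w=e_b^1$.

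Suppose $P=(d,\tilde e_d^4)$, where $\tilde e=\{a,d\}$ is a rival. If $a$ is not real, then $(a,\tilde e_a^4)\in\B(X')$ touches $d$, and (B) holds with $r=d$ and $w=\tilde e_d^3\preceq\tilde e_a^2\preceq e_a^2$. If $a$ is real, extend the path by $\tilde e$ and $a$. By regularity $e$ and $\tilde e$ are not both edges, so that $|b|>K$ and $b$ is not real. Then $(b,e_b^2)\in\B(X')$ touches $a$, and we take $w=e_a^1$.\prfe

Iterating lemma \ref{key} leads to the following objects. A \emph{chain} with $n$ links is a tree constructed from a particle $z$ in $n$ steps, starting with $Z_1=\{z\}$. At step $j$ one chooses a ray $s_j$, already present, whose ancestors all belong to $Z_j$. From $s_j$ grows the $j$-th \emph{branch}, which is the final part of a path and consists of $m_j\ge0$ new encounters. The ancestries of its side rays are added as well. The set of the new particles is $Z_{j+1}$, and the last ray of the branch is $b_j$. Necessarily $m_j\ge1$ for $j<n$. It is further required that
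\begin{equation}\label{causal}
\sum_{j=1,6,11,\dots;\ j\le n-4}\rho_j\le2T,
\end{equation}
where $\rho_j$ is the Euclidean distance in $\R^4$ between the lines of $b_j$ and $b_{j+3}$.

\begin{Lemma}\label{chain}
Let the particle $z$ carry a point of $\B(X)$ whose event $y$ is not later than $T$. Assume that all trees which contain $z$ and have at most $2K$ particles are regular. Then there is a chain starting from $z$, with set of particles $Z$, such that either
\begin{itemize}
\item[(I)] $K<|Z|\le2K$, or
\item[(II)] $|Z|\le K$ and $b_n$ is touched by a point of $\B(X\setminus Z)$ in the past of $y$.
\end{itemize}
Each side ray is born in the truncated gas of a configuration between $X\setminus Z$ and $X$.
\end{Lemma}
\prf Put $X_0=X$ and $X_j=X_{j-1}\setminus Z_j$. The given point $P_0$ belongs to $\B(X_0)\setminus\B(X_1)$, since its carrier is not in $X_1$. At step $j$ apply lemma \ref{key} to $P_{j-1}\in\B(X_{j-1})\setminus\B(X_j)$. The active path starts in $Z_j$ and all its rays have their ancestors in $X_{j-1}$. Adding its diagram gives a tree, by regularity, so the path does not return once it has left the tree constructed before. Let $s_j$ be its last ray in that tree. The ancestors of $s_j$ then belong to $Z_j$.

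Add the remaining encounters one at a time, each with the ancestry of its side ray. As soon as there are more than $K$ particles, stop; this gives (I). It necessarily happens in case (A), because in a tree the size of a ray is the number of its ancestors. If it does not happen, $b_j$ is touched by a point $P_j\in\B(X_j)$. If $P_j\in\B(X_{j+1})$, we have (II). Otherwise $Z_{j+1}$ is not empty and we continue. The procedure ends after at most $K$ steps.

For $j<n$, property (B) provides events $w_j$ on $b_j$, at nonnegative times, with $y\succeq w_1\succeq w_2\succeq\cdots$. Hence $\sum_j|w_j-w_{j+1}|\le\sqrt2\,T$, which implies (\ref{causal}).\prfe

To sum over the chains one has to keep the damping factors, since without them the sum over the ancestries may diverge in finite time \cite{ACI}. If $j\geq2$ and $s_j$ is not a ray of an encounter of the branch $j-1$, it belongs to an encounter in the ancestry of a side ray of that branch. The latest such encounter, and those which lead from it up to the side ray, form the $j$-th \emph{stem}. In all other cases the stem is empty. Let $k_j$ be the number of its encounters.

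The encounters of all the stems and branches form the \emph{skeleton}. The \emph{sources} are the initial ray of $z$ and those incoming rays of the skeleton which are not outgoing from it. If the skeleton has $u=\sum_j(k_j+m_j)$ encounters, there are $u+1$ sources. Their ancestries are disjoint and make up the rest of the chain. Let $\Gamma^*$ be the union of the families $\Gamma(a)$ of all sources $a$. Note that $\Gamma^*$ has no segment on $b_n$. By (\ref{free}), for the chain of lemma \ref{chain},
\begin{equation}\label{free2}
\Gamma^*\text{ is free in }X\setminus Z.
\end{equation}
For a type of chain, $\dd\Lambda$ will be restricted by (\ref{causal}) and by the ordering of the times along the branches.

\begin{Lemma}\label{sum}
Let $(\xi,p)$ denote either the line of $b_n$ or the initial line of $z$. For every $H\ge0$,
\[
\sum_{\text{\rm types of chains}}\lambda^{|Z|}\int H(\xi,p)V(\Gamma^*)\,\dd\Lambda\lesssim\sup_p\int H(\xi,p)\,\dd\xi .
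\]
\end{Lemma}
\prf Fix the type of the skeleton. Drop the condition that a source starts before its encounters in the skeleton. Then sum over the ancestry of one source at a time, taking its line as the chosen line in (\ref{measure}). By (W1) and (\ref{major}) we get an upper bound by treating each source as an initial ray with density $\bar f(p)$. After this, only $H$ depends on $\xi$. So the contribution of the skeleton is at most
\[
\|\bar f\|_{L^1}^{u+1}(2T)^u\,\Pi\,\sup_p\int H(\xi,p)\,\dd\xi .
\]
Here $\Pi$ is the probability that (\ref{causal}) holds and that the times are ordered along each stem and branch. It is computed with all parameters independent: the momenta of the sources have density proportional to $\bar f$, while $t_e$ and $\beta_e$ are uniform in $[0,T]$ and $\D$.

The rays of any encounter of the chain have all their ancestors in one set $Z_i\cup Z_{i+1}$, and those of $b_j$ lie in $Z_j\cup Z_{j+1}$. Hence $b_j$ and $b_{j+3}$ belong to no common encounter. Let $S_j$ consist of the stems and branches $j,\dots,j+3$ and of the encounters of the skeleton in their ancestry, and let $u_j$ be the number of its encounters. This is a connected part of the skeleton, it contains $b_j$ and $b_{j+3}$, and it involves only the particles of $Z_j\cup\dots\cup Z_{j+4}$. For $j=1,6,11,\dots$ these parts are disjoint. Thus the variables $\rho_j$ in (\ref{causal}) are independent and $\sum u_j\le u$.

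By lemma \ref{trees}(a), $\rho_j>0$ almost surely. For a given $u_j$ its law is one of finitely many, which do not depend on $K$. Consequently for each $\kappa\in(0,1)$ there is $\theta>0$ such that $\E e^{-\theta\rho_j}\le\kappa^24^{u_j}$ for all types of $S_j$. The sum (\ref{causal}) has at least $(n-4)/5$ terms, so by Markov's inequality its condition has probability at most $e^{2\theta T}\kappa^{2(n-4)/5}4^u$. The ordering of the times has probability $\prod_j(k_j!\,m_j!)^{-1}$. Taking the geometric mean,
\[
\Pi\le e^{\theta T}\kappa^{(n-4)/5}\,2^u\prod_{j=1}^n(k_j!\,m_j!)^{-1/2}.
\]
For given $k_j,m_j$ there are at most $C^{n+u}$ types of skeletons. Indeed, there are boundedly many choices at each encounter, and at most $4m_{j-1}+1$ choices of the ray to which the link $j$ is attached. The total factor is therefore at most
\[
e^{\theta T}\sum_{n\ge1}\kappa^{(n-4)/5}\,C^n\Big(\sum_{k\ge0}\frac{C^k}{\sqrt{k!}}\Big)^{2n},
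\]
with $C$ independent of $\kappa$. This is finite if $\kappa$ is small enough.\prfe

It remains to put the pieces together. It suffices to prove theorem \ref{main} for $t=T$. Let $\Omega_t=\{(s,x):0\le s\le t,\ |x|\le R-s\}$. Let $N(t)$ be the number of particles which carry a point of $\B(X)$ with event in $\Omega_t$. They start in $|x|\le R$, so that
\[
\delta_\eps(t):=\mu^{-1}\E N(t)\lesssim1 .
\]
Let $E_t(X)$ be the set of the lines $(\xi,p)$ touched by a point of $\B(X)$ with event in $\Omega_t$, and let $H_t(\xi,p)$ be the probability that $(\xi,p)\in E_t(X)$. At time $s$ there are at most $2N(s)$ such points, one for each particle in each gas. By lemma \ref{dyn}(d), applied with the levels $2$ and $4$,
\begin{equation}\label{flux}
\sup_p\int H_t(\xi,p)\,\dd\xi\le8\int_0^t\delta_\eps(s)\,\dd s .
\end{equation}

Apply lemma \ref{chain} to each particle counted in $N(t)$. By lemma \ref{cavity}(a), those which violate its assumption contribute $o(1)$ to $\delta_\eps(t)$. For fixed $K$ only finitely many types of chains occur. For the chains (I) use (\ref{free2}), (\ref{mecke}) and proposition \ref{trunc}(a), and then lemma \ref{sum} with the initial line of $z$ and $H=\mathbf 1_{|\xi|\le R}$. Since $|Z|>K$, they contribute at most $C\lambda^{-K}+o(1)$.

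Consider a type of chain (II), and let $(\xi,p)$ be the line of $b_n$. By (\ref{mecke}) and (\ref{free2}) its contribution is at most the integral, with respect to (\ref{measure}), of
\[
\E\big[\chi_\eps\,\mathbf 1_{E_t(X)}(\xi,p)\big],\qquad \chi_\eps=\mathbf 1(\Gamma^*_\eps\text{ is free in }X),
\]
where $\Gamma_\eps^*$ is the family at diameter $\eps$ and $\Gamma^*$ its limit. The two factors are not independent. However, the second does not depend on the vector $\tau=(t_e)$ of the times, and averaging in $\tau$ makes the first deterministic.

To see this, fix $\xi$, the $p_i$ and the $\beta_e$. The family $\Gamma^*$ has no segment on $b_n$. So, by lemma \ref{trees}(a), for almost all $(\tau,\tau')$ the segments of $\Gamma^*(\tau)$ and $\Gamma^*(\tau')$ all lie on distinct lines. Proposition \ref{trunc}(a), applied to the two families and to their union, gives
\[
\E\big[\big(\chi_\eps(\tau)-V(\Gamma^*(\tau))\big)\big(\chi_\eps(\tau')-V(\Gamma^*(\tau'))\big)\big]\to0 .
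\]
Hence $\E|\int h_\eps(\tau)(\chi_\eps-V(\Gamma^*))\,\dd\tau|\to0$ for any uniformly bounded deterministic functions $h_\eps$. We take for $h_\eps$ the density in (\ref{measure}) times the indicator that the parameters describe a chain. By dominated convergence in the other variables, the contribution of the type is at most $\int H_t(\xi,p)V(\Gamma^*)\,\dd\Lambda+o(1)$.

Summing over the types with lemma \ref{sum} and (\ref{flux}) we obtain
\[
\delta_\eps(t)\le o(1)+C\lambda^{-K}+C\int_0^t\delta_\eps(s)\,\dd s,\qquad t\in[0,T].
\]
By Fatou's lemma and Gr\"onwall's inequality, $\limsup_{\eps\to0}\delta_\eps(T)\lesssim\lambda^{-K}$.

Choose $R$ so that $\varphi$ vanishes for $|x|>R-T$. Then the sums $\mu^{-1}\sum_i\varphi$ for the two gases at time $T$ differ by at most $2\|\varphi\|_\infty N(T)/\mu$. By proposition \ref{trunc}(b) and lemma \ref{pde}, the upper limit of the expectation in theorem \ref{main} is at most $C\lambda^{-K}$. Since $K$ is arbitrary, the theorem follows.\prfe

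\section{Convergence of the truncated gas}
This section contains the proof of proposition \ref{trunc}. The integer $K$ is fixed, and only the truncated gas is considered.

Let $\Gamma_\eps\to\Gamma$ and let $V_\eps(\Gamma_\eps)$ be the probability that $\Gamma_\eps$ is free. If it is not free, consider its earliest encounter with a ray $a$ which is alive at level $2$. Time is measured at the event of level $4$ on the test segment, and is denoted by $s$. By lemmas \ref{trees} and \ref{cavity}(a), up to an event of vanishing probability this encounter is unique and forms, with the ancestry of $a$, a regular tree.

For any regular tree of this form, with set of particles $Z$, let $\Gamma_\eps'$ consist of the part of $\Gamma_\eps$ before $s$, of $\Gamma(a)$, and of the part of $a$ before its event of level $4$. We claim that the tree describes the earliest such encounter if and only if $\Gamma_\eps'$ is free in $X\setminus Z$. For the part of $\Gamma_\eps$ this follows from lemma \ref{cavity}(c). For the other segments the necessity is proved as in (\ref{free}). Conversely, suppose that they are free in $X\setminus Z$. By lemma \ref{cavity}(c), no edge outside the tree is a collision on these segments. Since no rival is an edge, induction along the ancestry shows that all its encounters are collisions and that $a$ is alive.

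Therefore (\ref{mecke}) and (\ref{measure}) give
\[
V_\eps(\Gamma_\eps)=1-\sum_{\sigma\in\Gamma}\ \sum_{|a|\le K}\int V_\eps(\Gamma_\eps')\,\dd\Lambda+o(1),
\]
where the second sum runs over the types of $a$. By lemma \ref{trees}(a), for almost all parameters $\Gamma_\eps'\to\Gamma'=\Gamma_{<s}\cup\Gamma(a,s)$, where $\Gamma_{<s}$ is the part of $\Gamma$ before $s$. The function $V$ satisfies the same identity without error, because by (W2)
\[
\sum_{\sigma\in\Gamma}\ \sum_{|a|\le K}\int V(\Gamma')\,\dd\Lambda=\sum_{\sigma\in\Gamma}\int_\sigma\nu[f^K]\,V(\Gamma_{<s})\,\dd s=1-V(\Gamma).
\]
Let $W_m(t)$ be the supremum of $\limsup_{\eps\to0}|V_\eps(\Gamma_\eps)-V(\Gamma)|$ over the convergent families with at most $m$ segments whose limit lies in the time interval $[0,t]$. This is a nondecreasing function, bounded by one. By Fatou's lemma,
\[
W_m(t)\le mC_K\int_0^tW_{m+2K}(s)\,\dd s .
\]
If all the $W_m$ vanish on $[0,t_0]$, iteration yields
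\[
W_m(t)\le\frac{(C_K(t-t_0))^k}{k!}\prod_{j=0}^{k-1}(m+2Kj).
\]
The right hand side tends to zero as $k\to\infty$ when $2KC_K(t-t_0)<1$. After finitely many steps $W_m(T)=0$, which is part (a).

For part (b) we may assume that $\varphi\ge0$ and that $\varphi$ vanishes for $|x|>R-T$. Let $Y$ be the sum of $\varphi/\mu$ over the rays alive at time $T$. Let $Y_L\le Y$ be the part due to the rays whose ancestry is an $L$-regular tree, and put $M=\int\varphi f^K(T)\,\dd x\,\dd p$. By lemmas \ref{trees}(b) and \ref{cavity}(a),
\begin{equation}\label{YL}
\lim_{L\to\infty}\limsup_{\eps\to0}\E(Y-Y_L)=0 .
\end{equation}
As above, a ray $a$ whose ancestry is a regular tree, with set of particles $Z$, is alive at time $T$ if and only if $\Gamma(a,T)$ is free in $X\setminus Z$. Part (a), (\ref{mecke}) and (W2) then give $\E Y\to M$.

The square $Y_L^2$ is a sum over pairs of rays $a,\tilde a$, with sets of ancestors $Z,\tilde Z$. If $Z$ and $\tilde Z$ are within distance $L+K+3$ in the graph, the pair lies in one diagram of bounded size. By lemma \ref{trees}(b) such pairs contribute $O(\mu^{-1})$ to $\E Y_L^2$. For the other pairs, lemma \ref{cavity}(b) shows that the removal of $\tilde Z$ does not affect the rays which have an encounter with $\Gamma(a,T)$, and similarly with the roles exchanged. Hence $\Gamma(a,T)\cup\Gamma(\tilde a,T)$ is free in $X\setminus(Z\cup\tilde Z)$. In the limit these segments almost surely lie on distinct lines, so part (a) gives $\limsup_{\eps\to0}\E Y_L^2\le M^2$. It follows that
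\[
\limsup_{\eps\to0}\E(Y_L-M)^2\le2M\limsup_{\eps\to0}\E(Y-Y_L).
\]
Together with (\ref{YL}) this shows that $\E|Y-M|\to0$, and proposition \ref{trunc} is proved.\prfe

\end{document}
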